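\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Age}{\mathrm{Age}}
\newcommand{\Mean}{\mathcal{M}}
\newcommand{\Sh}{\mathbf{Sh}}
\newcommand{\Cont}{\mathbf{Cont}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}

\title{Amenable expansions\\ of binary Fra\"iss\'e limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finitely bounded homogeneous structure in a binary relational language has a countably categorical expansion with amenable automorphism group, and interpret the result in terms of atomic toposes. For these structures, this answers a question of Bodirsky, Hubi\v{c}ka and Kone\v{c}n\'y.
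\end{abstract}

\section{Amenable expansions of Fra\"iss\'e limits}

This section states the main theorem and reduces it to a finiteness property of means, which is established in the next section.

Caramello \cite{OC1,OC2} showed that the atomic topos attached to an amalgamation class is the topos of continuous actions of the automorphism group of its limit. One would like to know how far the amalgamation property by itself restricts this group. Bodirsky, Pinsker and Tsankov \cite{BPT} asked whether every homogeneous structure in a finite relational language has a Ramsey expansion of the same kind; by \cite{KPT}, this amounts to an expansion with extremely amenable automorphism group. Bodirsky, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BHK} have just given a finitely bounded counterexample of arity four. They ask what happens in arity two (their Question 1), and whether there is always at least a precompact homogeneous expansion with \emph{amenable} automorphism group (their Question 3). We answer the latter question for all finitely bounded structures of arity two.

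We begin with the terminology. Structures are relational and at most countable.

\begin{definition}
A structure is \emph{homogeneous} if every isomorphism between finite substructures extends to an automorphism. It is \emph{binary} if its language is finite and consists of symbols of arity at most two. It is \emph{$k$-bounded} if a finite structure embeds in it as soon as all its substructures with at most $k$ points do. A structure in a finite language is \emph{finitely bounded} if it is $k$-bounded for some $k$.
\end{definition}

Automorphism groups carry the topology of pointwise convergence. A permutation group is \emph{oligomorphic} if it has finitely many orbits on $n$-tuples for each $n$; for the automorphism group of a structure this is equivalent to countable categoricity. A \emph{flow} is a continuous action on a non-empty compact Hausdorff space, and a group is \emph{amenable} if each of its flows has an invariant regular probability measure.

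\begin{theorem}\label{main}
Every finitely bounded binary homogeneous structure has a homogeneous expansion whose automorphism group is oligomorphic and amenable.
\end{theorem}

\begin{remark}
No primitivity, strong amalgamation or explicit amalgamation procedure is assumed. To our knowledge, amenable or Ramsey expansions of binary structures had so far been obtained from a classification or from additional hypotheses on amalgamation; see for example \cite{JLNW,HN}. One does need to expand: the automorphism group of the dense local order is not amenable (see \cite{PS}). For arbitrary countably categorical structures the conclusion is false, by \cite[Corollary 3.11]{EHN}.

Theorem \ref{main} does not settle Question 1 of \cite{BHK}, since we do not obtain extreme amenability. Nor do we show that the expansion can be taken in a finite language, which is a further part of their Question 3.
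\end{remark}

We shall twice use the following standard consequence of Fra\"iss\'e's theorem (cf.\ \cite{KPT}). Let $M$ be homogeneous and let $\mathcal K$ be a Fra\"iss\'e class of expansions of members of $\Age(M)$. Suppose that every extension in $\Age(M)$ of the reduct of some $A\in\mathcal K$ is the reduct of an extension of $A$ in $\mathcal K$. Then the reduct of the limit of $\mathcal K$ is isomorphic to $M$. We call such a class \emph{reasonable}.

By a \emph{measure} on a set $X$ we mean a positive linear functional on $\ell^\infty(X)$, that is, a finite, finitely additive measure on all subsets of $X$. A \emph{mean} is a measure of mass one. The means form a weak$^*$ compact convex set $\Mean(X)$, which contains $X$ as the set of Dirac measures. If a semigroup $\Gamma$ acts on $X$, then for $m\in\Mean(\Gamma)$ and a measure $\nu$ on $X$ we put
\[
(m\nu)(f)=\int\Big(\int f(gx)\,dm(g)\Big)\,d\nu(x).
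\]
Fubini's theorem fails for means, so the order matters: \emph{the left factor is always the inner integral}. This operation makes $\Mean(\Gamma)$ a semigroup acting on the measures on $X$. The map $\nu\mapsto m\nu$ is affine, monotone, continuous and preserves mass, and $m\mapsto mx$ is continuous for each point $x$.

The next lemma is a familiar fact about affine enveloping semigroups (cf.\ \cite{Glasner}).

\begin{lemma}\label{band}
For every semigroup $\Gamma$ there is a non-empty closed convex right ideal $R$ of $\Mean(\Gamma)$ such that $uv=v$ for all $u,v\in R$. In particular $unu=u$ for all $u\in R$ and $n\in\Mean(\Gamma)$.
\end{lemma}

\begin{proof}
By compactness there is a minimal non-empty closed convex right ideal $R$. For $u\in R$, the continuous affine map $v\mapsto uv$ has a fixed point in $R$, by the Markov--Kakutani theorem. Its fixed points in $R$ form a closed convex right ideal, which is therefore all of $R$. The last assertion holds because $un\in R$.
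\end{proof}

\begin{definition}
Let a group $\Gamma$ act on a set $X$. A mean $m\in\Mean(\Gamma)$ has \emph{width at most $d$} on $X$ if there is a measure $\rho$ of mass at most $d$ with $mx\le\rho$ for all $x\in X$. The action has width at most $d$ if some mean does. A structure $P$ has width at most $d$ if the action of $\Aut(P)$ on $P$ does.
\end{definition}

\begin{lemma}\label{width}
Let a group $\Gamma$ act on $X$.
\begin{enumerate}
\item[(i)] If $m$ has width at most $d$ on $X$, so do $mn$ and $nm$, for every $n\in\Mean(\Gamma)$.
\item[(ii)] Suppose that for every finite $B\subseteq X$ there are a mean $m_B$ and a measure $\rho_B$ of mass at most $d$ with $m_Bb\le\rho_B$ for all $b\in B$. Then the action has width at most $d$.
\item[(iii)] If $X$ is a structure of width at most $d$ and $\Gamma$ induces a dense subgroup of $\Aut(X)$, then the action of $\Gamma$ has width at most $d$.
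\end{enumerate}
\end{lemma}

\begin{proof}
For (i), $mnx$ is an average of means $mx'\le\rho$, while $nmx\le n\rho$. For (ii), take a cluster point of the net $(m_B,\rho_B)$. For (iii), given $B$, push the mean on $\Aut(X)$ forward along a map which sends each automorphism to an element of $\Gamma$ agreeing with it on $B$, and apply (ii).
\end{proof}

\begin{lemma}\label{criterion}
Let $H$ be the automorphism group of a structure. Suppose that there is $m\in\Mean(H)$ such that, for finite tuples $a$, the mean $ma$ depends only on the orbit of $a$. Then $H$ is amenable.
\end{lemma}

\begin{proof}
The hypothesis says that $m$ is invariant under right translation on the bounded functions of the form $g\mapsto\varphi(ga)$. Let $K$ be a flow and $x\in K$. For $f\in C(K)$, the function $g\mapsto f(g^{-1}x)$ is a uniform limit of functions of this form. Hence $f\mapsto\int f(g^{-1}x)\,dm(g)$ is an invariant state on $C(K)$.
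\end{proof}

Finite width plays for Moore's convex Ramsey property \cite{Moore} the role that finite Ramsey degree plays for the Ramsey property. The following proposition is the convex counterpart of the construction of Ramsey expansions in \cite{Zucker1,NVT}; related results on coprecompact amenable subgroups are in \cite{Zucker2}.

\begin{proposition}\label{reduction}
Let $M$ be homogeneous in a finite language, and suppose that $G=\Aut(M)$ has finite width on each of its orbits on finite tuples. Then $M$ has a homogeneous expansion whose automorphism group is oligomorphic and amenable.
\end{proposition}

\begin{proof}
Take $R\subseteq\Mean(G)$ as in Lemma \ref{band}, and let $u$ be an extreme point of $R$. Since $u=umu$ for every $m$, Lemma \ref{width}(i) shows that $u$ has finite width on each orbit, and hence on each $M^n$.

For $E\subseteq G$ with $u(E)>0$, let $u_E$ be $u$ conditioned on $E$. Then $uu_E=u$. This is clear if $u(E)=1$; otherwise $u=uu$ is a proper convex combination of the elements $uu_E$ and $uu_{G\setminus E}$ of $R$.

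Now let $a\in M^n$, $f\in\ell^\infty(M^n)$ and $F(x)=(ux)(f)$. If the set $E=\{g:F(ga)>F(a)+\varepsilon\}$ had positive measure for some $\varepsilon>0$, we would get $F(a)=(uu_Ea)(f)\ge F(a)+\varepsilon$. The same applies to $-f$, so
\[
(ua)\{x:|F(x)-F(a)|\le\varepsilon\}=1\qquad(\varepsilon>0).
\]
It follows that any finitely many distinct means $ua_1,\dots,ua_r$ are concentrated on disjoint sets, so that a measure dominating all of them has mass at least $r$. Thus $a\mapsto ua$ takes finitely many values on $M^n$. Applying the displayed formula to finitely many functions which separate these values, we see that $ua$ is concentrated on the class $[a]=\{x:ux=ua\}$.

Let $M^*$ be the expansion of $M$ by all these classes. The mean $ua$ determines the $G$-orbit of $a$ and, by projection, the class of every tuple formed from entries of $a$. So the classes are exactly the quantifier-free types of $M^*$.

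The age of $M^*$ has the amalgamation property. Indeed, suppose that $b_1,b_2$ have subtuples $a_1,a_2$ with $ua_1=ua_2$. The corresponding projections of $[b_1]$ and $[b_2]$ both have measure one for $ua_1$, so they meet. This age is also reasonable, because $M$ is homogeneous. Its limit $N$ is therefore isomorphic to an expansion of $M$, and $H=\Aut(N)$ is oligomorphic.

Fix an embedding $\iota:M^*\to N$. Given a tuple $b$ in $N$, choose $b'$ in $M^*$ of the same type. For all $g$ in a set of $u$-measure one we have $gb'\in[b']$, so we can choose $h_g\in H$ with $h_gb=\iota(gb')$. Let $m_b$ be the image of $u$ under $g\mapsto h_g$. If $a$ is formed from entries of $b$ and $a'$ is the corresponding tuple of entries of $b'$, then $m_ba=\iota_*(ua')$, which depends only on the type of $a$. A cluster point of the $m_b$, as $b$ exhausts $N$, satisfies the hypothesis of Lemma \ref{criterion}.
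\end{proof}

\section{The width of a binary limit}

Fix $k\ge3$. By a \emph{$k$-limit} we mean a non-empty $k$-bounded binary homogeneous structure. In a given language there are finitely many $k$-limits up to isomorphism.

In this section `type' means quantifier-free type. The \emph{colour} $c(x,y)$ is the type of the pair $(x,y)$, so the type of a tuple is determined by the colours of its pairs of entries. For a sequence $Z=(z_1,\dots,z_n)$ we write $c(x,Z)$ for $(c(x,z_1),\dots,c(x,z_n))$.

Let $S$ be a $k$-limit with automorphism group $G$, and let $W\subseteq S$ be finite. A \emph{locus over $W$} is an orbit on $S$ of the pointwise stabilizer $G_W$, and a \emph{sort} is a locus over $\emptyset$. We call $S$ \emph{transitive} if it has one sort. We write $S_W$ for the expansion of $S$ by a unary predicate for each locus over $W$. Unions of parameter sets and tuples are denoted by juxtaposition.

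\begin{lemma}\label{basic}
Let $S$ be a $k$-limit.
\begin{enumerate}
\item[(i)] $S_W$ is a $k$-limit with automorphism group $G_W$.
\item[(ii)] A non-empty union of sorts is a $k$-limit, and $G$ induces a dense subgroup of its automorphism group.
\item[(iii)] An orbit $O\subseteq S^n$, with one binary relation for each type of a pair of its elements, is a transitive $k$-limit, and $G$ induces a dense subgroup of $\Aut(O)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $S$ is binary, the union of a partial isomorphism of $S_W$ with the identity on $W$ is a partial isomorphism of $S$. This gives homogeneity. Let $C$ be a finite structure whose substructures with at most $k$ points embed in $S_W$. Its unary predicates prescribe how to glue it to $W$, and the substructures with at most two points show that this prescription is consistent. Any $k$ points of the glued structure involve at most $k$ points of $C$, and so embed in $S$. Hence the glued structure embeds in $S$, and by homogeneity it does so over $W$.

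Part (ii) is immediate.

(iii) A partial isomorphism of $O$ induces a partial isomorphism on coordinates, which gives homogeneity and density. Let $C$ be a finite structure whose substructures with at most $k$ points embed in $O$. Its relations prescribe equalities and colours on $C\times\{1,\dots,n\}$. As $k\ge3$, the prescribed equality is an equivalence relation compatible with the colours. Any $k$ points of the quotient embed in $S$, so the quotient embeds in $S$, and $C$ embeds in $O$.
\end{proof}

\begin{definition}
A \emph{family over $W$} is a finite family $\bX=(X_i)_{i\in I}$ of loci over $W$, not necessarily distinct. A \emph{configuration} in $\bX$ consists of a finite tuple from each $X_i$; these tuples are its \emph{parts}. The \emph{age} of $\bX$ is the set of types, over $\emptyset$, of configurations in $\bX$. A \emph{refinement} of $\bX$ is a family $(X'_i)_{i\in I}$ over some $W'\supseteq W$ with $X_i'\subseteq X_i$ for all $i$. It is \emph{faithful} if it has the same age as $\bX$.
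\end{definition}

If $Z$ is a finite sequence in one member of $\bX$ and the $\alpha_i$ are sequences of colours, we write $\bX[Z;(\alpha_i)]$ for the family of sets $\{x\in X_i:c(x,Z)=\alpha_i\}$. When these sets are non-empty they form a refinement over $WZ$.

\begin{lemma}\label{families}
Let $\bX$ be a family over $W$.
\begin{enumerate}
\item[(i)] Configurations in $\bX$ of the same type are conjugate under $G_W$.
\item[(ii)] Suppose that $\bX'$ has the same age as $\bX$, and that $a$ in $\bX$ and $a'$ in $\bX'$ have the same type. Then for each extension of $a$ in $\bX$ there is an extension of $a'$ in $\bX'$ of the same type.
\item[(iii)] For a given index set there are finitely many ages. Moreover $\bX$ has a \emph{test configuration} $t$: all parts of $t$ are non-empty, and every refinement which contains a configuration of the type of $t$ is faithful.
\item[(iv)] Whether $\bX[Z;(\alpha_i)]$ is a faithful refinement depends only on the age of $\bX$, the index of the member containing $Z$, the type of $Z$ and the $\alpha_i$.
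\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the homogeneity of $S_W$. For (ii), realize the type of the extension in $\bX'$ and use (i) to move it over $a'$. Since $S_W$ is $k$-bounded, a type belongs to the age of a family as soon as its restrictions to at most $k$ entries do. This gives (iii): take for $t$ a configuration containing every type in the age which has at most $k$ entries. For (iv), by (i) a type belongs to the age of $\bX[Z;(\alpha_i)]$ if and only if its extension by $Z$, with the colours $\alpha_i$, belongs to the age of $\bX$.
\end{proof}

A choice of loci which is possible on every finite set need not be realized by actual parameters on the whole structure. The next lemma replaces the parameters by a homogeneous unary expansion. Its proof adapts a device from the classification of homogeneous graphs and tournaments \cite{LW,Lachlan}: the structures which tolerate all extensions of a given kind form an amalgamation class.

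Let $S$ be a $k$-limit, $W\subseteq S$ a finite set and $\cJ$ a set of sorts. For each $U\in\cJ$ let $\sigma(U)\subseteq U$ be a locus over $W$. A \emph{labelling} of a subset of $S$ assigns to each of its points a locus over $W$. A labelling $\lambda$ of a finite set $C$ is \emph{realizable} if some $g\in\Aut(S)$ satisfies $gx\in\lambda(x)$ for all $x\in C$. A labelling of $S$ is \emph{admissible} if its finite restrictions are realizable and it takes the constant value $\sigma(U)$ on each $U\in\cJ$. We regard labellings as unary expansions.

\begin{lemma}\label{lachlan}
If there is an admissible labelling, then there is an admissible labelling $\lambda$ such that $(S,\lambda)$ is a $k$-limit whose age contains the age of every admissible labelling.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the union of the ages of the admissible labellings. The set of admissible labellings is invariant under $\Aut(S)$. So a labelled finite set $C\subseteq S$ belongs to $\mathcal A$ if and only if its labelling extends to an admissible one. By compactness this is equivalent to the following condition:
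\begin{itemize}
\item[$(\dagger)$] the labelling of $C$ agrees with $\sigma$ on $C\cap\bigcup\cJ$, and for every finite $D\subseteq\bigcup\cJ$ its extension by $\sigma$ to $C\cup D$ is realizable.
\end{itemize}
If $C\cup D$ is not realizable then, as $S_W$ is $k$-bounded, some subset $F$ of it with at most $k$ points is not realizable, and $C\cap F$ violates $(\dagger)$. Since $S$ is also $k$-bounded, membership in $\mathcal A$ is decided on substructures with at most $k$ points.

To prove amalgamation, let $B_1,B_2\in\mathcal A$ have a common, possibly empty, substructure $A$. Consider triples $(b_1,b_2,d)$ of tuples in $S$ such that $b_i$ enumerates a copy of the reduct of $B_i$, the two copies agree on $A$, and $d$ lies in $\bigcup\cJ$. Call such a triple \emph{correct} if the entries of $b_i$ lie in the loci prescribed by $B_i$ and the entries of $d$ lie in those prescribed by $\sigma$. Let $\Phi(b_1,b_2,d)$ be the set of types of $b_1'b_2'$, where $(b_1',b_2',d')$ ranges over the correct triples such that $b_i'd'$ has the type of $b_id$ for $i=1,2$. This finite set is non-empty: by $(\dagger)$ each $b_id$ has a conjugate lying in the prescribed loci, and an element of $G_W$ makes the two conjugates agree on $A$ and on $d$.

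Choose a triple for which $\Phi$ is minimal under inclusion. As $\Phi$ depends only on the types of $b_1d$ and $b_2d$, we may take the triple to be correct, so that $\Phi$ contains the type of $b_1b_2$. For any tuple $d''$ in $\bigcup\cJ$ we have $\Phi(b_1,b_2,dd'')\subseteq\Phi(b_1,b_2,d)$, and equality holds by minimality. Hence some correct triple reproduces the types of $b_1dd''$, of $b_2dd''$ and of $b_1b_2$. Since $S$ is binary, it is conjugate to $(b_1,b_2,dd'')$. Thus $b_1b_2$, with each point labelled by its own locus, satisfies $(\dagger)$ and is an amalgam in $\mathcal A$.

So $\mathcal A$ is a Fra\"iss\'e class. It is reasonable, since its members extend to admissible labellings, and its limit gives the required $\lambda$.
\end{proof}

We also need a family of random words which is stable under the identification of letters. It serves as a convex substitute for the theorem of Graham and Rothschild \cite{GR}. Fix a translation-invariant mean $\mu$ on the positive integers. Let $I=\{i_1<\dots<i_m\}$ be a non-empty finite ordered set. For positive integers $n=(n_i)_{i\in I}$, let $U_n$ be the uniform distribution on the words in which each $i$ occurs exactly $n_i$ times. Put
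\[
\Lambda_I=\int\!\cdots\!\int U_n\;d\mu(n_{i_1})\cdots d\mu(n_{i_m}),
\]
where the integral over $n_{i_1}$ is innermost.

\begin{lemma}\label{shuffle}
Let $\varphi:I\to I'$ be onto, and order $I'$ according to least preimages. Applying $\varphi$ letter by letter sends $\Lambda_I$ to $\Lambda_{I'}$.
\end{lemma}

\begin{proof}
The image of $U_n$ is $U_{n'}$, where $n'_j$ is the sum of the $n_i$ over the fibre of $j$. In each fibre, the variable of the least element is integrated first. By translation invariance the result does not depend on the other variables of that fibre, so their integrals may be omitted. What remains is the definition of $\Lambda_{I'}$.
\end{proof}

\begin{theorem}\label{finite}
Every transitive $k$-limit has finite width.
\end{theorem}

The proof is by induction on the age, a method used for partition problems in \cite{ES,Zucker3}. Given a finite set $B$, we name points one after another until each $b\in B$ lies in a locus of smaller age. Induction then bounds the law of $b$ by a measure which depends on what $b$ has seen up to that moment. The main task is to randomize the named points so that these histories have boundedly many laws.

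\begin{proof}
Let $P$ be a transitive $k$-limit with more than one point, $G=\Aut(P)$, and $\Sigma$ its finite set of colours. Keeping the language fixed, we argue by induction on the number $r(P)$ of isomorphism types of substructures with at most $k$ points.

Call a non-empty subset of $P$ \emph{full} if it has the same age as $P$, and \emph{thin} otherwise. Let $S$ be a $k$-limit which is a unary expansion of $P$. Each sort $U$ of $S$ is a transitive $k$-limit in the language of $P$. If $U$ is full it is isomorphic to $P$, and if it is thin then $r(U)<r(P)$. So the induction hypothesis gives a number $d_0$, independent of $S$, which bounds the width of every thin sort. By Lemma \ref{width}(iii) and (i), multiplying one mean for each thin sort, we obtain the following fact.

\medskip\noindent
\textbf{(1)} \emph{For every such $S$, some mean on $\Aut(S)$ has width at most $d_0$ on each thin sort.}

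\medskip
If some such $S$ has only thin sorts, then (1) proves the theorem. We therefore assume from now on:
\begin{itemize}
\item[$(*)$] every $k$-limit which is a unary expansion of $P$ has a full sort.
\end{itemize}

\noindent
\textbf{(2)} \emph{Let $\bX=(X_i)_{i\in I}$ be a family over $W$ in $P$, and let $J\subseteq I$ be such that $X_i$ is full for all $i\notin J$. Then every faithful refinement $(X_j')_{j\in J}$ of $(X_j)_{j\in J}$, over a set $W'$, extends to a faithful refinement of $\bX$ over $W'$.}

\medskip
It suffices to treat $I=J\cup\{i\}$. Faithfulness implies that equal loci have equal refinements. If $X_i=X_j$ for some $j\in J$, take $X_i'=X_j'$.

Otherwise consider $S=P_W$, with parameter set $W'$ and $\sigma(X_j)=X_j'$ for $j\in J$. By faithfulness and Lemma \ref{families}(i), each finite subset of $S$ has a conjugate whose points in $X_j$ lie in $X'_j$ for all $j\in J$. By compactness there is an admissible labelling; let $\lambda$ be the one given by Lemma \ref{lachlan}. Its restriction to $X_i\cong P$ is a $k$-limit, so by $(*)$ the points of $X_i$ with some label $X_i'$ form a full set. Any configuration in $\bX$ can be moved by $G_W$ so that its $i$-th part lies in this set. Its labelling by $\lambda$ is realizable, so it has a conjugate in $(X_l')_{l\in I}$. This proves (2).

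\medskip
Call a pair $(X,Y)$ of loci over a finite set $W_0$ \emph{cutting} if $X$ is full and, for some $x\in X$ and $y\in Y$, the locus of $x$ over $W_0y$ is thin. The pair $(P,P)$ over $\emptyset$ is cutting, as we see by taking $x=y$. Fix a cutting pair $(X,Y)$, over $W_0$, whose age is minimal under inclusion. Let $\Delta$ be the set of colours $\gamma$ for which $\{x\in X:c(x,y)=\gamma\}$ is non-empty and thin, where $y\in Y$. The set $\Delta$ is non-empty and depends only on the age of the pair.

\medskip\noindent
\textbf{(3)} \emph{Let $(X',Y')$ be a refinement of $(X,Y)$ over $W$ with $X'$ full, and let $x\in X'$ and $y\in Y'$. The locus of $x$ over $Wy$ is thin if and only if $c(x,y)\in\Delta$, and in that case the refinement is faithful.}

\medskip
Indeed, if $c(x,y)\in\Delta$ then the locus is contained in a thin set. If the locus is thin then $(X',Y')$ is cutting. By minimality it has the age of $(X,Y)$, and hence $c(x,y)\in\Delta$.

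\medskip
A \emph{view} is a triple $(Z,\alpha,\beta)$ such that $(X,Y)[Z;\alpha,\beta]$ is a faithful refinement, where $Z$ is a finite sequence in $Y$ considered up to its type. By Lemma \ref{families}(iv), a view can be realized in any pair which has the age of $(X,Y)$. So the views form a monoid $\cV$ under
\[
(Z,\alpha,\beta)(Z',\alpha',\beta')=(ZZ',\alpha\alpha',\beta\beta'),
\]
where $Z'$ is realized with $c(z',Z)=\beta$ for each of its entries $z'$.

The central fact is that a view can be imposed on one locus in such a way that all the other relevant loci receive one of finitely many fixed transforms of it.

\medskip\noindent
\textbf{(4)} \emph{There is a finite set $\Theta$ of maps $\cV\to\cV$ with the following property. Let $\bX=(X_1,\dots,X_m,Y')$ be a family over $W\supseteq W_0$, where each $X_j\subseteq X$ is full and $Y'\subseteq Y$. Let $D$ be the set of $j$ for which $(X_j,Y')$ is a faithful refinement of $(X,Y)$, and let $i\in D$. Then there are $\theta_{ij}\in\Theta$ $(j\in D)$, with $\theta_{ii}$ the identity, such that for every view $v=(Z,\alpha,\beta)$, with $Z$ realized in $Y'$, there is a faithful refinement $\bX[Z;\alpha_1,\dots,\alpha_m,\beta]$ satisfying}
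\[
(Z,\alpha_j,\beta)=\theta_{ij}(v)\qquad(j\in D).
\]

We first construct $\Theta$. Fix a test configuration $t=(t_X,t_Y)$ for $(X,Y)$. Let $Y^t$ be the set of $z\in Y$ such that $c(\cdot,z)$ is constant on $t_X$ and constant on $t_Y$. It is a union of loci over $W_0t$. A finite sequence in $Y^t$, together with its colours from $t_X$ and from $t_Y$, is a view. Every view arises in this way, since a faithful refinement contains a conjugate of $t$.

Consider the pairs $(S,\cY)$ such that
\begin{itemize}
\item $S$ is a $k$-limit which is a unary expansion of $P_{W_0t}$;
\item $\cY$ is a set of sorts of $S$ contained in $Y^t$;
\item every finite subset of $Y^t$ has a $G_{W_0t}$-conjugate inside $\bigcup\cY$.
\end{itemize}
One such pair consists of $P_{W_0t}$ and all its sorts in $Y^t$. Let $N_l$ be the number of $U\in\cY$ with $r(U)=l$, and fix a pair for which $(N_{r(P)},N_{r(P)-1},\dots,N_0)$ is lexicographically least.

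For each view $v=(Z,\alpha,\beta)$ fix a sequence $Z_v$ in $\bigcup\cY$ which gives rise to it. For a map $\tau:\cY\to\Sigma$, let $\tau(Z_v)$ be the sequence of values of $\tau$ on the sorts of the entries of $Z_v$. Put $\theta_\tau(v)=(Z,\tau(Z_v),\beta)$ if this is a view, and $\theta_\tau(v)=v$ otherwise. Let $\Theta$ be the finite set of all the $\theta_\tau$. The map $\tau$ which records the colour from $t_X$ gives the identity.

Now let $\bX$ and $i$ be given. After moving $W$ and $\bX$ by an element of $G_{W_0}$, we may assume that $t$ lies in $(X_i,Y')$. Extend $t$ to a test configuration $s=(s_1,\dots,s_m,s_Y)$ for $\bX$, and let $w$ be a tuple enumerating $W$ and $s$. Call $z\in Y^t$ \emph{regular for $w$} if $z\in Y'$ and $c(\cdot,z)$ is constant on each part of $s$. Its \emph{profile} is the element of $\Sigma^m$ formed by its colours from $s_1,\dots,s_m$. We transport these notions to the conjugates of $w$ under $G_{W_0t}$, which we call the \emph{copies} of $w$. They have the following lifting property:
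\begin{itemize}
\item[(L)] If $Z\subseteq Z_1\subseteq Y^t$ are finite and the points of $Z$ are regular for a copy of $w$, then the points of $Z_1$ are regular for a copy which gives the same profiles on $Z$.
\end{itemize}
To see this we may suppose that the first copy is $w$. The configuration $(t,Z)$ lies in $(X_i,Y')$, which has the age of $(X,Y)$. By Lemma \ref{families}(i) and (ii), after moving $Z_1$ by an element of $G_{W_0tZ}$ we may assume that $Z_1\subseteq Y'$. The loci over $WZ$ of the parts of $s$ form a faithful refinement $\bX'$ of $\bX$. The loci over $WZ_1$ of $t_X$ and $t_Y$ refine the corresponding two members of $\bX'$ faithfully, because $t$ is a test configuration. By (2) they extend to a faithful refinement $\bX''$ of $\bX'$ over $WZ_1$. By Lemma \ref{families}(ii), $t$ extends in $\bX''$ to a configuration $s'$ of the type of $s$. Both $s$ and $s'$ lie in $\bX'$, so they are conjugate under $G_{WZt}$. Thus $(W,s')$ is the required copy, and (L) is proved.

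For $\cJ\subseteq\cY$, call a map $\tau:\cJ\to\Sigma^m$ \emph{good} if for every finite $Z\subseteq\bigcup\cJ$ there is a copy of $w$ for which, for each $U\in\cJ$, the points of $Z\cap U$ are regular with profile $\tau(U)$. The empty map is good. Take a good $\tau$ with maximal domain $\cJ$. We claim that $\cJ=\cY$.

By (L), every finite subset of $\bigcup\cY$ is regular for some copy of $w$, with profiles given by $\tau$ on its points in $\bigcup\cJ$. The copies fall into finitely many orbits under $\Aut(S)$ and the finite subsets form a directed set, so one orbit serves for all of them. Fix $w'$ in this orbit. Within a sort $U\in\cY$ the colour from $t_Y$ is constant. Hence the points of $U$ which are regular for $w'$ with a given profile, if there are any, form a single locus of $S$ over $w'$; we call these loci regular. For $U\in\cJ$, let $\sigma(U)$ be the regular locus in $U$ with profile $\tau(U)$. By compactness there is an admissible labelling of $S$, by loci over $w'$, in which all points of $\bigcup\cY$ have regular labels.

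Let $S^+=(S,\lambda)$ be given by Lemma \ref{lachlan}, and let $\cY^+$ be the set of sorts of $S^+$ in $\bigcup\cY$ which have a regular label. The age of $S^+$ contains that of the labelling just found. So every finite subset of $\bigcup\cY$ has an $\Aut(S)$-conjugate in $\bigcup\cY^+$, and $(S^+,\cY^+)$ is one of the pairs considered above. Each $U\in\cJ$ is still a single sort of $S^+$.

Let $U\in\cY\setminus\cJ$, and let $U^+\in\cY^+$ be contained in $U$. Suppose that $U^+$ has the same age as $U$, in the language of $P$. Then every finite subset of $U\cup\bigcup\cJ$ can be moved by $\Aut(S)$ into $U^+\cup\bigcup\cJ$, where its labelling by $\lambda$ is realizable. So the profile of the label of $U^+$ extends $\tau$ to a good map on $\cJ\cup\{U\}$, contrary to maximality. Hence $r(U^+)<r(U)$. In passing from $\cY$ to $\cY^+$, then, the sorts in $\cJ$ are kept and each other sort is replaced by finitely many sorts with smaller $r$. By the choice of $(S,\cY)$, this forces $\cJ=\cY$, as claimed.

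Write $\tau=(\tau_1,\dots,\tau_m)$. For each view $v=(Z,\alpha,\beta)$, some $G_{W_0t}$-conjugate of $Z_v$ is regular for $w$ with profiles given by $\tau$. Since $s$ is a test configuration, Lemma \ref{families}(iv) shows that
\[
\bX[Z;\tau_1(Z_v),\dots,\tau_m(Z_v),\beta]
\]
is a faithful refinement. For $j\in D$ it follows that $(Z,\tau_j(Z_v),\beta)$ is a view, so we may take $\theta_{ij}=\theta_{\tau_j}$. As $t_X$ is contained in $s_i$, the map $\theta_{ii}$ is the identity. This proves (4). By Lemma \ref{families}(iv), the same maps $\theta_{ij}$ serve for every family which has the age of $\bX$.

\medskip
Let $B\subseteq X$ be finite. A \emph{schedule} for $B$ consists of a finite sequence $Z=(z_1,\dots,z_n)$ in $Y$ and an index $l_b$ for each $b\in B$ such that, writing $y=z_{l_b}$ and $Z'=(z_1,\dots,z_{l_b-1})$,
\[
v_b=(Z',c(b,Z'),c(y,Z'))\in\cV\quad\text{and}\quad\gamma_b=c(b,y)\in\Delta .
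\]

\noindent
\textbf{(5)} \emph{There is a measure $\kappa$ on $\cV\times\Delta$ with the following property: for every finite $B\subseteq X$ there is a mean on the schedules for $B$ under which the law of each $(v_b,\gamma_b)$ is at most $\kappa$.}

\medskip
By Lemma \ref{band}, fix $e\in\Mean(\cV)$ with $ene=e$ for all $n\in\Mean(\cV)$. Write $e_\theta$ for the image of $e$ under $\theta\in\Theta$. For each non-empty linearly ordered subset $\pi$ of $\Theta$ put
\[
\kappa_\pi=\int e\,e_{\theta_1}\cdots e_{\theta_n}\;d\Lambda_\pi(\theta_1\cdots\theta_n).
\]
Let $\kappa$ be the sum of the finitely many means $\kappa_\pi\otimes\delta_\gamma$, for all such $\pi$ and all $\gamma\in\Delta$. It does not depend on $B$.

We build a schedule in rounds, starting from the empty sequence. Let $Z$ be the sequence built so far, and call $b\in B$ \emph{live} if its locus over $W_0Z$ is full. If there is a live point, choose $y\in Y$ such that
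\[
D=\{b\text{ live}:c(b,y)\in\Delta\}
\]
is non-empty; this is possible because $G_{W_0}$ is transitive on $X$. Order $D$ arbitrarily. Let $\bX$ be the family consisting of the loci over $W_0Z$ of the live points, indexed by these points, and the locus of $y$. By (3), for each $b\in D$ the triple $v^0_b=(Z,c(b,Z),c(y,Z))$ is a view. Take the maps $\theta_{ib}$, for $i,b\in D$, from (4).

Given a word $i_1\cdots i_n$ over $D$ and views $v_1,\dots,v_n$, apply (4) $n$ times in succession, the $l$-th time with the index $i_l$ and the view $v_l$. Each application appends a block of points from the current locus of $y$ and refines the family faithfully. By faithfulness, we can conjugate the block over $W_0$ and the points already listed so that the live points and $y$ lie in the refined family. All live points therefore remain live, and the view associated with $b\in D$ and $y$ becomes
\[
v^0_b\,\theta_{i_1b}(v_1)\cdots\theta_{i_nb}(v_n).
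\]
End the round by appending $y$, and let $l_b$ be its index for $b\in D$. By (3), exactly the points of $D$ cease to be live. We randomize the round by integrating the word against $\Lambda_D$ and, inside that integral, $v_n,\dots,v_1$ against $e$, with $v_1$ innermost. Later rounds are integrated inside earlier ones.

After at most $|B|$ rounds no point is live and we have a schedule, with sequence $Z$ say. Given a further view $v_0=(Z_0,\alpha_0,\beta_0)$, faithfulness allows us to realize $Z_0$ so that $c(b,Z_0)=\alpha_0$ for all $b\in B$ and $c(z,Z_0)=\beta_0$ for all entries $z$ of $Z$. Replacing $Z$ by $Z_0Z$ gives a schedule in which each $v_b$ has been multiplied on the left by $v_0$. We integrate $v_0$ against $e$, as the innermost integral of all. This defines a mean on schedules.

Fix $b\in B$, and fix the values of all variables belonging to the rounds before the one in which $b\in D$. Then $v^0_b$, $\gamma_b$, $D$ and the $\theta_{ib}$ are fixed, and $(v_b,\gamma_b)$ does not depend on the later rounds. So the remaining integrals give $v_b$ the law
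\[
\int e\,v^0_b\,e_{\theta_{i_1b}}\cdots e_{\theta_{i_nb}}\;d\Lambda_D(i_1\cdots i_n).
\]
The mean $\Lambda_D$ is concentrated on words containing the letter $b$, and $e_{\theta_{bb}}=e$. By the identity $ene=e$, the factor $v^0_b$ can therefore be deleted. By Lemma \ref{shuffle}, applied to $i\mapsto\theta_{ib}$, what remains is one of the $\kappa_\pi$. Hence the law of $(v_b,\gamma_b)$ is an average of means $\kappa_\pi\otimes\delta_\gamma$, and (5) follows.

\medskip
It remains to turn schedules into means on $G_{W_0}$. In each $G_{W_0}$-orbit of finite sequences in $Y$ choose a representative, by induction on length, so that initial segments of representatives are representatives. For each representative $Q$, fact (1) gives a mean $m_Q$ on $G_{W_0Q}$ and, for each thin locus $U$ over $W_0Q$, a measure $\rho_{Q,U}$ of mass at most $d_0$ such that $m_Qx\le\rho_{Q,U}$ for all $x\in U$.

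Given a schedule with sequence $Z$ of length $n$, choose $g\in G_{W_0}$ which carries $Z$ to its representative. Let $Q_1,\dots,Q_n$ be the non-empty initial segments of that representative, and put
\[
n_Z=m_{Q_1}m_{Q_2}\cdots m_{Q_n}\,g\in\Mean(G_{W_0}).
\]
Let $b\in B$ and $l=l_b$. Since $\gamma_b\in\Delta$, the locus $U$ of $gb$ over $W_0Q_l$ is thin. The factors $m_{Q_{l+1}},\dots,m_{Q_n}$ are concentrated on automorphisms which preserve $U$, so
\[
n_Zb\le m_{Q_1}\cdots m_{Q_{l-1}}\,\rho_{Q_l,U}.
\]
The right-hand side has mass at most $d_0$. It depends only on the type of $(z_1,\dots,z_l,b)$, which is determined by $(v_b,\gamma_b)$. Denote it by $\rho(v_b,\gamma_b)$, and put $\rho(v,\gamma)=0$ for pairs which occur in no schedule. Let $m_B$ be the integral of $n_Z$ against the mean given by (5). Then
\[
m_Bb\le\int\rho(v,\gamma)\,d\kappa(v,\gamma)\qquad(b\in B),
\]
and the measure on the right has mass at most $d_0\,\kappa(\cV\times\Delta)$. By Lemma \ref{width}(ii), $G_{W_0}$ has finite width on $X$. Since it acts by automorphisms of $X$ and $X\cong P$, the structure $P$ has finite width.
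\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The given structure $M$ is a $k$-limit for some $k\ge3$. By Lemma \ref{basic}(iii), Theorem \ref{finite} and Lemma \ref{width}(iii), $\Aut(M)$ has finite width on each of its orbits on finite tuples. Now apply Proposition \ref{reduction}.
\end{proof}

\begin{remark}
The step which does not carry over to the Ramsey property is the deletion of $v^0_b$ in (5). If $e$ is a minimal idempotent ultrafilter, the elements $ene$ form a group which need not be trivial.
\end{remark}

\section{Consequences for toposes and flows}

Let $M$ be homogeneous and let $\mathcal C$ be the category whose objects are the members of $\Age(M)$ and whose arrows are the embeddings. We use the equivalence
\[
\Sh(\mathcal C^{\mathrm{op}},J_{at})\simeq\Cont(\Aut(M))
\]
between sheaves for the atomic topology and continuous actions on discrete sets. It was obtained in \cite{OC1} under a Galois condition, and without that condition in \cite{OC2}. Amenability can be expressed in terms of this topos alone.

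\begin{definition}
A connected atomic topos is \emph{amenable} if every Boolean algebra $\mathfrak B$ in it with $0\ne1$ admits an arrow to the constant object $[0,1]$ which is additive on disjoint pairs and sends $1$ to $1$.
\end{definition}

\begin{lemma}\label{toposamenable}
Let $H$ be the automorphism group of a structure. Then $\Cont(H)$ is amenable if and only if $H$ is amenable.
\end{lemma}

\begin{proof}
A Boolean algebra in $\Cont(H)$ is an ordinary Boolean algebra on which $H$ acts with open stabilizers, and an arrow as in the definition is an invariant finitely additive probability measure on it. The Stone space of such an algebra is a flow, so the measure exists when $H$ is amenable.

Conversely, consider the algebra of all sets $\{g\in H:ga\in A\}$, where $a$ is a finite tuple and $A$ is a set of tuples. Right translation acts on it with open stabilizers. An invariant measure on this algebra extends, by the Hahn--Banach theorem, to a mean on $H$, and this mean satisfies the hypothesis of Lemma \ref{criterion}.
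\end{proof}

\begin{theorem}
Let $\mathcal C$ be a finitely bounded Fra\"iss\'e class in a finite binary relational language. Then there are a Fra\"iss\'e class $\mathcal D$ with countably categorical limit and a surjective geometric morphism
\[
f:\Sh(\mathcal D^{\mathrm{op}},J_{at})\longrightarrow\Sh(\mathcal C^{\mathrm{op}},J_{at})
\]
whose domain is amenable and whose inverse image sends each atom to a finite coproduct of atoms.
\end{theorem}

\begin{proof}
Let $M$ be the limit of $\mathcal C$, let $N$ be the expansion given by Theorem \ref{main}, and put $\mathcal D=\Age(N)$. The inclusion $\Aut(N)\subseteq\Aut(M)$ induces a geometric morphism $\Cont(\Aut(N))\to\Cont(\Aut(M))$. Its inverse image is restriction of the action, which is faithful, so the morphism is a surjection. Its domain is amenable by Lemma \ref{toposamenable}. Every transitive continuous $\Aut(M)$-set is a quotient of an orbit in some $M^n$, and so has finitely many orbits under $\Aut(N)$.
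\end{proof}

The conclusion of Theorem \ref{main} passes to structures which need not be binary or homogeneous.

\begin{corollary}\label{interpretable}
Let $M'$ be interpretable without parameters in a finitely bounded binary homogeneous structure $M$; for instance, let $M'$ be a first-order reduct of $M$. Then $M'$ has a countably categorical expansion with amenable automorphism group.
\end{corollary}

\begin{proof}
Let $N$ be the expansion of $M$ given by Theorem \ref{main}. The interpretation gives a continuous homomorphism $\Aut(N)\to\Aut(M')$ with oligomorphic image. The closure of this image is amenable, and it is the automorphism group of the expansion of $M'$ by its orbits on tuples.
\end{proof}

A flow is \emph{strongly proximal} if the orbit closure of every probability measure on it contains a Dirac measure. The \emph{Furstenberg boundary} of a group is its universal minimal strongly proximal flow \cite{Glasner}. Our last statement follows from Corollary \ref{interpretable} by a standard argument (cf.\ \cite{Zucker2}).

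\begin{corollary}
Let $M'$ be as in Corollary \ref{interpretable} and $G=\Aut(M')$. Every $G$-flow carries a probability measure with oligomorphic stabilizer, and the Furstenberg boundary of $G$ is metrizable.
\end{corollary}

\begin{proof}
Let $H\subseteq G$ be a closed, oligomorphic and amenable subgroup, and let $K$ be a $G$-flow. Then $H$ fixes a probability measure $\nu$ on $K$. Since $H$ is oligomorphic, $V\backslash G/H$ is finite for every open subgroup $V$. So the completion of $G/H$ in the right uniformity is compact and metrizable. The map $gH\mapsto g\nu$ is uniformly continuous and extends to this completion; hence $\overline{G\nu}$ is metrizable. If $K$ is minimal and strongly proximal, then $\overline{G\nu}$ contains all the Dirac measures, and $K$ is metrizable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHK} M. Bodirsky, J. Hubi\v{c}ka and M. Kone\v{c}n\'y, \emph{A counterexample to the Ramsey expansion conjecture}, arXiv:2612.28215 (2026).

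\bibitem{BPT} M. Bodirsky, M. Pinsker and T. Tsankov, \emph{Decidability of definability}, J. Symbolic Logic 78 (2013), 1036--1054.

\bibitem{OC1} O. Caramello, \emph{Fra\"iss\'e's construction from a topos-theoretic perspective}, arXiv preprint (2008); Log. Univers. 8 (2014), 261--281.

\bibitem{OC2} O. Caramello, \emph{Topological Galois theory}, Adv. Math. 291 (2016), 646--695.

\bibitem{ES} M. El-Zahar and N. Sauer, \emph{On the divisibility of homogeneous directed graphs}, Canad. J. Math. 45 (1993), 284--294.

\bibitem{EHN} D. M. Evans, J. Hubi\v{c}ka and J. Ne\v{s}et\v{r}il, \emph{Automorphism groups and Ramsey properties of sparse graphs}, Proc. London Math. Soc. 119 (2019), 515--546.

\bibitem{Glasner} S. Glasner, \emph{Proximal flows}, Lecture Notes in Math. 517, Springer, 1976.

\bibitem{GR} R. L. Graham and B. L. Rothschild, \emph{Ramsey's theorem for $n$-parameter sets}, Trans. Amer. Math. Soc. 159 (1971), 257--292.

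\bibitem{HN} J. Hubi\v{c}ka and J. Ne\v{s}et\v{r}il, \emph{All those Ramsey classes}, Adv. Math. 356 (2019), 106791.

\bibitem{JLNW} J. Jasi\'nski, C. Laflamme, L. Nguyen Van Th\'e and R. Woodrow, \emph{Ramsey precompact expansions of homogeneous directed graphs}, arXiv:1310.6466.

\bibitem{KPT} A. S. Kechris, V. G. Pestov and S. Todorcevic, \emph{Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups}, Geom. Funct. Anal. 15 (2005), 106--189.

\bibitem{Lachlan} A. H. Lachlan, \emph{Countable homogeneous tournaments}, Trans. Amer. Math. Soc. 284 (1984), 431--461.

\bibitem{LW} A. H. Lachlan and R. E. Woodrow, \emph{Countable ultrahomogeneous undirected graphs}, Trans. Amer. Math. Soc. 262 (1980), 51--94.

\bibitem{Moore} J. T. Moore, \emph{Amenability and Ramsey theory}, Fund. Math. 220 (2013), 263--280.

\bibitem{NVT} L. Nguyen Van Th\'e, \emph{Finite Ramsey degrees and Fra\"iss\'e expansions with the Ramsey property}, arXiv:1705.10582.

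\bibitem{PS} M. Pawliuk and M. Soki\'c, \emph{Amenability and unique ergodicity of automorphism groups of countable homogeneous directed graphs}, arXiv:1712.09461.

\bibitem{Zucker1} A. Zucker, \emph{Topological dynamics of automorphism groups, ultrafilter combinatorics, and the Generic Point Problem}, Trans. Amer. Math. Soc. 368 (2016), 6715--6740.

\bibitem{Zucker2} A. Zucker, \emph{Maximally highly proximal flows}, Ergodic Theory Dynam. Systems 41 (2021), 2220--2240.

\bibitem{Zucker3} A. Zucker, \emph{On big Ramsey degrees for binary free amalgamation classes}, arXiv:2004.13162.

\end{thebibliography}

\end{document}
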